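\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator\LP{LP}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\Top{top}
\def\GL{{\mathrm{GL}}}
\def\dom{{\mathrm{dom}}}
\def\HH{\mathcal H}
\def\OO{\mathcal O}
\def\WW{\widetilde W}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\title{A multiplicity formula for affine Deligne--Lusztig varieties:\\ Class polynomials via the double Bruhat graph}
\author{Claude}
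\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove a closed formula for the Newton components of an arbitrary Iwahori double coset in the cocenter of the Iwahori--Hecke algebra. It is an alternating sum over paths in the double Bruhat graph, of the same shape as Kostant's multiplicity formula. It yields the full point counting polynomial of every Newton stratum at Iwahori level, and every class polynomial of $\GL_n$. This replaces Schremmer's estimates for affine Deligne--Lusztig varieties by an identity that needs no splitness, integrality or regularity hypothesis.
\end{abstract}

\section{Introduction}
The special fibre of a Shimura variety with Iwahori level carries a Kottwitz--Rapoport stratification and a Newton stratification. Affine Deligne--Lusztig varieties, introduced by Rapoport \cite{Rap}, model the way in which these strata meet.

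Let $G$ be a reductive group over a non-archimedean local field $F$. Write $\breve F$ for the completed maximal unramified extension and $\sigma$ for its Frobenius. Fix a $\sigma$-stable Iwahori subgroup $I$. For $x$ in the extended affine Weyl group $\WW$ and $b\in G(\breve F)$, put
\[
X_x(b)=\{gI\in G(\breve F)/I\mid g^{-1}b\sigma(g)\in IxI\}.
\]
The $\sigma$-centralizer $J_b(F)$ acts on this variety. The $\sigma$-conjugacy class $[b]$ is determined by its Newton point $\nu(b)$ and its Kottwitz point $\kappa(b)$. Most of the literature addresses the following questions.
\begin{enumerate}[(Q1)]
\item Is $X_x(b)$ non-empty?
\item What is its dimension?
\item How many $J_b(F)$-orbits of top dimensional irreducible components are there?
\end{enumerate}

These questions ask for the leading term of a finer invariant. The $\sigma$-twisted cocenter of the Iwahori--Hecke algebra has a basis $T_\OO$ indexed by the $\sigma$-conjugacy classes $\OO$ of $\WW$. The \emph{class polynomials} are defined by $T_x\equiv\sum_\OO f_{x,\OO}T_\OO$. They are polynomials in $Q=q^{1/2}-q^{-1/2}$. Each $\OO$ lies in one class $[b]$, and we write $\ell(\OO)$ for its minimal length. The polynomial
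\begin{equation}\label{eq:N}
N_{x,b}=\sum_{\OO\subset[b]}q^{(\ell(x)+\ell(\OO))/2}f_{x,\OO}
\end{equation}
counts the rational points of the Newton stratum $IxI\cap[b]$, see \cite[Section~3]{HNY}. By a theorem of He, its degree and leading coefficient answer (Q1)--(Q3). We study the finer questions.
\begin{enumerate}[(Q1)]\setcounter{enumi}{3}
\item What is the whole polynomial $N_{x,b}$?
\item What are the individual class polynomials $f_{x,\OO}$?
\end{enumerate}

Deligne--Lusztig reduction computes these polynomials by recursion on $\ell(x)$. The recursion has been solved in type $\widetilde A_2$ \cite{Yang} and for elements with finite Coxeter part \cite{HNY}. Questions (Q1) and (Q2) can also be expressed through folded galleries of length $\ell(x)$ \cite{GHKR,MST}. Schremmer discovered that in many cases a much smaller object suffices: the double Bruhat graph of Naito--Watanabe \cite{NW}, whose vertex set is the finite Weyl group $W$.

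\begin{theorem}[{\cite[Theorem~5.7]{SchI}}]\label{thm:known}
Let $G$ be split, $x=wt^\mu\in\WW$ and $\nu(b)$ integral.
\begin{enumerate}[(a)]
\item Certain paths from $u$ to $wu$ of weight $u^{-1}\mu-\nu(b)$, for $u\in W$, give a necessary condition for $X_x(b)\neq\emptyset$. They also bound the dimension, and the number of orbits of components that attain this bound.
\item If $x$ is superparabolic with constant $3\langle\mu^\dom-\nu(b),\rho\rangle$, these paths answer (Q1) and (Q2). If in addition $\nu(b)$ is regular, they answer (Q3).
\end{enumerate}
\end{theorem}

The sequel \cite{SchII} treats quasi-split groups. It answers (Q1) and (Q2) for all $[b]$ when $\mu$ is sufficiently regular. It answers (Q5) when the distance of $\mu$ from the walls is large compared with $\mu^\dom-\nu(b)$. Under a hypothesis of the latter kind, Sadhukhan \cite{Sad} expresses the answer to (Q3) through Demazure modules.

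We show that the double Bruhat graph answers (Q4) with no hypothesis on $x$ or $[b]$. To simplify the notation, let $G$ be split for the rest of this introduction.

Let $x=wt^\mu$, and let $v\in W$ be the shortest element for which $v^{-1}\mu$ is dominant. For $u\in W$, choose a reflection order that begins with the positive roots $\beta$ satisfying $v^{-1}u\beta<0$. Rotate this order cyclically, so that these roots come last. We consider the paths $p$ from $u$ to $wu$ that are increasing for the rotated order. Put $\lambda(p)=u^{-1}\mu-\wt(p)$, and let $\sgn(p)$ have one factor $-1$ for each edge whose root was moved to the end.

Let $\Delta_\nu$ be the set of simple roots orthogonal to $\nu=\nu(b)$, and put $D(u)=\{\alpha\in\Delta_\nu\mid v^{-1}u\alpha<0\}$. Denote by $P_u(\nu)$ the set of paths as above such that
\[
\lambda(p)-\nu=\sum_{\alpha\in\Delta_\nu}c_\alpha\alpha^\vee,\qquad\text{where }c_\alpha>0\iff\alpha\in D(u).
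\]

\begin{theorem}[{Cf.\ Theorem~\ref{thm:main}\,(a)}]\label{thm:introN}
For all $x$ and $[b]$ with $\kappa(x)=\kappa(b)$, we have
\[
N_{x,b}=q^{\ell(x)/2}\sum_{u\in W}(-1)^{\#D(u)}\sum_{p\in P_u(\nu)}\sgn(p)\,Q^{\ell(p)}q^{\langle\lambda(p),\rho\rangle},
\]
where the right side converges as a Laurent series in $q^{-1/2}$.
\end{theorem}

Every path in this formula has at most $\#\Phi^+$ edges, however long $x$ is. The term $u=v$ plays the role of Kostant's partition function, and the others are the Weyl group corrections. We deduce the formula from an identity in the cocenter, which also sees the individual classes $\OO$.

\begin{theorem}[{Cf.\ Theorems~\ref{thm:main} and~\ref{thm:GL}}]
Let $\kappa(x)=\kappa(b)$.
\begin{enumerate}[(a)]
\item The Newton component $\sum_{\OO\subset[b]}f_{x,\OO}T_\OO$ is an explicit finite sum indexed by pairs of paths in the double Bruhat graph.
\item Each $f_{x,\OO}$ is obtained by summing over these pairs the values of finitely many exponential polynomials, which do not depend on $x$.
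\item For $G=\GL_n$, every class polynomial is given by an explicit identity between path sums and symmetric functions.
\end{enumerate}
\end{theorem}

There are two consequences for (Q1)--(Q3). First, write $\mu^\dom-\nu(b)=\sum_\alpha n_\alpha\alpha^\vee$ in the simple coroots. All correction terms vanish if $\langle\mu^\dom,\alpha\rangle>n_\alpha$ for every simple root $\alpha$, and this inequality is sharp (Corollary~\ref{cor:stable} and Example~\ref{ex:sharp}). For comparison, \cite[Corollary~5.9]{SchI} requires $\langle\mu^\dom,\alpha\rangle\geq3\sum_\beta n_\beta$. Second, for a fixed group, (Q1)--(Q3) can be answered for all $x$ and $[b]$ in time polynomial in the number of digits of $\mu$ and $\nu(b)$ (Corollary~\ref{cor:time}).

The proof has two parts. Section~\ref{sec:newton} expresses the Newton components through constant terms. The result is an Iwahori--Hecke form of Clozel's integration formula \cite{Clo89,Clo90}, and its last step is Langlands' combinatorial lemma. We prove it from the theory of minimal length elements of He--Nie \cite{HN14,HN15}; constant terms on these cocenters are also studied in \cite{CH}. Truncated traces were applied to Newton strata by Kret \cite{Kret}; see also \cite{Kel} for trace formulas for these strata. Section~\ref{sec:dbg} computes all constant terms of $T_x$ in terms of paths. It uses the classical intertwining elements \cite{Lus}, whose expansion is a version of the Yang--Baxter calculus of \cite{BFP,SchI}. Section~\ref{sec:adlv} combines the two parts.

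Two things are not achieved here. The general formula has signs, so it does not come from a decomposition of $X_x(b)$ into pieces indexed by our paths. Also, for a general group we prove that the exponential polynomials in (b) exist, but we do not tabulate them. They are not needed for (Q1)--(Q4).

\section{Notation}
The field $F$ may have any characteristic. Let $G$ be quasi-split, with maximal torus $T$ in a Borel subgroup, both defined over $F$. Write $X$ for the coinvariants of $X_*(T)$ under inertia. We assume that $X$ is torsion-free, which holds if $G$ is unramified or adjoint. Any reductive group can be reduced to this case by passing to the quasi-split inner form of its adjoint group \cite[Section~2]{GHN}.

We have $\WW=W\ltimes X$. Let $\Phi$ be the reduced root system whose affine Weyl group is $W\ltimes\mathbb Z\Phi^\vee\subseteq\WW$. Its positive and simple roots are $\Phi^+\supseteq\Delta$, and $2\rho$ is the sum of the positive roots. The Frobenius acts with finite order and preserves $X$, $\Delta$ and the length function. The $\sigma$-average of $\lambda\in X_{\mathbb Q}$ is denoted $\lambda^\diamond$.

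The letters $J,K,L$ always denote $\sigma$-stable subsets of $\Delta$. We write $|J|_\sigma$ for the number of $\sigma$-orbits in $J$. Put $\WW_J=W_J\ltimes X$, and let $W^J$ be the set of minimal representatives of $W/W_J$. For dominant $\nu$, put $\Delta_\nu=\{\alpha\in\Delta\mid\langle\nu,\alpha\rangle=0\}$.

Our length conventions are those of \cite{SchI}. In particular, $\Phi^+(\cdot)$ is the indicator function of $\Phi^+$. An element $v\in W$ is \emph{length positive} for $x=wt^\mu$ if $\langle\mu,v\alpha\rangle+\Phi^+(v\alpha)-\Phi^+(wv\alpha)\geq0$ for all $\alpha\in\Phi^+$. The set $\LP(x)$ of these elements contains the shortest $v$ with $v^{-1}\mu$ dominant. By \cite[Section~2.2]{Sch22},
\begin{equation}\label{eq:LP}
v\in\LP(x)\iff\ell(x)=\langle v^{-1}\mu,2\rho\rangle-\ell(v)+\ell(wv).
\end{equation}

For $y=at^\lambda\in\WW$, define $\nu_y\in X_{\mathbb Q}$ by $y\sigma(y)\cdots\sigma^{m-1}(y)=t^{m\nu_y}$, where $m$ is sufficiently divisible. For $d\in W$ we have
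\begin{equation}\label{eq:newton}
a\sigma(\nu_y)=\nu_y,\qquad\nu_{d^{-1}y\sigma(d)}=d^{-1}\nu_y,\qquad\nu_y-\lambda^\diamond\in\mathbb Q\Phi_J^\vee\ \text{ if }a\in W_J.
\end{equation}
The dominant conjugate of $\nu_y$ is $\sigma$-invariant and depends only on the $\sigma$-conjugacy class $\OO$ of $y$. We denote it by $\nu(\OO)$. The notation $\OO\subset[b]$ means that $\nu(\OO)=\nu(b)$ and $\kappa(\OO)=\kappa(b)$.

Let $q$ be an indeterminate, $R=\mathbb Z[q^{\pm1/2}]$ and $Q=q^{1/2}-q^{-1/2}$. The Iwahori--Hecke algebra $\HH$ has the $R$-basis $(T_y)_{y\in\WW}$. We have $T_yT_{y'}=T_{yy'}$ if lengths add, and $T_s^2=1+QT_s$ for simple affine reflections $s$. The Bernstein elements satisfy $\theta_\lambda\theta_{\lambda'}=\theta_{\lambda+\lambda'}$, and $\theta_\lambda=T_{t^\lambda}$ for dominant $\lambda$. They span a subalgebra $\mathcal A\cong R[X]$. By \cite[Section~3]{Lus}, the centre of $\HH$ is $\mathcal A^W$, the elements
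\[
\Theta_y=T_a\theta_\lambda\qquad(y=at^\lambda\in\WW)
\]
form a basis of $\HH$, and
\begin{equation}\label{eq:bernstein}
\theta_\lambda T_{s_\alpha}-T_{s_\alpha}\theta_{s_\alpha\lambda}=Q\,\frac{\theta_\lambda-\theta_{s_\alpha\lambda}}{1-\theta_{-\alpha^\vee}}\qquad(\alpha\in\Delta).
\end{equation}
The $\Theta_y$ with $y\in\WW_J$ span a subalgebra $\HH_J$, which is the Iwahori--Hecke algebra of $\WW_J$. Let $\chi:\HH\to R$ be the character $T_y\mapsto q^{\ell(y)/2}$. It satisfies $\chi(\theta_\lambda)=q^{\langle\lambda,\rho\rangle}$.

The cocenter $\overline\HH_J$ is the quotient of $\HH_J$ by the span of the twisted commutators $hh'-h'\sigma(h)$. Equality in a cocenter is written $\equiv$. We use the following results of He and He--Nie.

\begin{theorem}\label{thm:he}
\begin{enumerate}[(a)]
\item \textup{\cite[Theorem~6.7]{HN14}} For $y$ of minimal length in $\OO$, the image $T_\OO$ of $T_y$ in $\overline\HH$ depends only on $\OO$. These images form a basis. The class polynomials $f_{x,\OO}$ lie in $\mathbb Z_{\geq0}[Q]$ and vanish unless $\kappa(x)=\kappa(\OO)$.
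\item \textup{\cite[Theorem~2.3]{He14}} Each $\OO$ contains a minimal length element $cx'$ of the following form. The element $x'$ is straight, meaning that all products $x'\sigma(x')\cdots\sigma^m(x')$ are length additive. The element $c$ lies in a finite group $W_S$, generated by a set $S$ of simple affine reflections with $x'\sigma(S)x'^{-1}=S$.
\item \textup{\cite[Theorem~6.1]{He14}, \cite[Theorem~2.19]{He16}, cf.\ \cite[Section~3.2]{HNY}} Define $N_{x,b}$ by \eqref{eq:N}. Then $X_x(b)\neq\emptyset$ if and only if $N_{x,b}\neq0$. In this case $\dim X_x(b)=\deg N_{x,b}-\langle\nu(b),2\rho\rangle$, and the leading coefficient of $N_{x,b}$ is the number of $J_b(F)$-orbits of top dimensional irreducible components.
\end{enumerate}
\end{theorem}

\section{Newton components}\label{sec:newton}
The aim of this section is a formula for the projection of $\overline\HH$ onto the span of the $T_\OO$ with a given Newton point. We first describe left multiplication in the basis $\Theta_y$.

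\begin{lemma}\label{lem:theta}
Let $x=wt^\mu$ and $y=at^\lambda$.
\begin{enumerate}[(a)]
\item For a simple affine reflection $s$, we have $T_s\Theta_y\in\Theta_{sy}+R\Theta_y$.
\item If $a\in\LP(x)$, then $T_x\Theta_y=\Theta_{xy}$. In particular, $T_x=T_{wv}\theta_{v^{-1}\mu}T_v^{-1}$ for all $v\in\LP(x)$.
\item If $\ell(x_1x)=\ell(x_1)+\ell(x)$, then $\LP(x_1x)\subseteq\LP(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\lambda$ is dominant, then $\ell(y)=\ell(a)+\langle\lambda,2\rho\rangle$ and $\Theta_y=T_y$. In general, we thus have $\Theta_y=T_{yt^\xi}\theta_{-\xi}$ for $\xi$ far inside the dominant chamber. This proves (a). For such $\xi$,
\[
\ell(xyt^\xi)-\ell(yt^\xi)=\langle a^{-1}\mu,2\rho\rangle-\ell(a)+\ell(wa).
\]
By \eqref{eq:LP}, we have $a\in\LP(x)$ if and only if the product $x\cdot yt^\xi$ is length additive. This gives (b) and (c).
\end{proof}

\begin{definition}
Let $\nu\in X_{\mathbb Q}$ be dominant and $\sigma$-invariant, and put $K=\Delta_\nu$. An element $h\in\HH_K$ is \emph{pure of slope $\nu$} if, for each $y\in\WW_K$, the product $h\Theta_y$ is a linear combination of elements $\Theta_{y'y}$ with $\nu_{y'}=\nu$.
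\end{definition}

By \eqref{eq:newton}, the condition $\nu_{y'}=\nu$ forces $y'\in\WW_K$. The next lemma is a weak form of the Bernstein presentation of the cocenter \cite{HN15}.

\begin{lemma}\label{lem:pure}
Every $T_\OO$ is represented by a pure element of slope $\nu(\OO)$.
\end{lemma}
\begin{proof}
Put $\nu=\nu(\OO)$ and $K=\Delta_\nu$. Choose $cx'\in\OO$ as in Theorem~\ref{thm:he}\,(b). Since $x'\sigma$ normalizes the finite group $W_S$, we have $\nu_{c'x'}=\nu_{x'}$ for all $c'\in W_S$. In particular $\ell(c'x')\geq\langle\nu,2\rho\rangle=\ell(x')$. So $x'$ is minimal in $W_Sx'$, and $T_{cx'}=T_cT_{x'}$. Take $v\in W^K$ with $v\nu=\nu_{x'}$, and put
\[
h=T_v^{-1}T_cT_{x'}T_{\sigma(v)}\equiv T_\OO.
\]

For sufficiently divisible $m$, the product $\sigma(x')\cdots\sigma^{m-1}(x')\,x'=t^{m\sigma(v)\nu}$ is length additive. Lemma~\ref{lem:theta}\,(c) gives $\sigma(v)W_K\subseteq\LP(x')$. Hence $T_{x'}T_{\sigma(v)}\Theta_y=\Theta_{x'\sigma(v)y}$ for all $y\in\WW_K$.

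By Lemma~\ref{lem:theta}\,(a), multiplication by $T_c$ turns this into a linear combination of the elements $\Theta_{vy'y}$, where $y'=v^{-1}c'x'\sigma(v)$ and $c'\in W_S$. Each such $y'$ has $\nu_{y'}=\nu$. Therefore $y'\in\WW_K$ and $\Theta_{vy'y}=T_v\Theta_{y'y}$. So $h\Theta_y$ has the required form, and the case $y=1$ shows that $h\in\HH_K$.
\end{proof}

\begin{definition}
For $J\subseteq K$, the right $\HH_J$-module $\HH_K$ has the basis $T_a$, $a\in W_K\cap W^J$. For $h\in\HH_K$, write $h\sigma(T_a)=\sum_{a'}T_{a'}A(h)_{a',a}$. The \emph{constant term} of $h$ is $r^K_J(h)=\tr A(h)\in\HH_J$. We abbreviate $r_J=r^\Delta_J$.
\end{definition}

Matrices over $\HH_J$ satisfy $\tr(BA)\equiv\tr(A\sigma(B))$. A change of basis replaces $A(h)$ by $B^{-1}A(h)\sigma(B)$, so it preserves the class of the trace in $\overline\HH_J$. If $B$ is the matrix of left multiplication by $h$, then $A(hh')=BA(h')$ and $A(h'\sigma(h))=A(h')\sigma(B)$. Thus $r^K_J$ induces a map $\overline\HH_K\to\overline\HH_J$. We need the Mackey formula in the following form.

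\begin{lemma}\label{lem:mackey}
For $d\in W$, let $\phi_d$ be the $R$-linear map $\Theta_y\mapsto\Theta_{d^{-1}yd}$. For any $J,K$ and $h\in\HH_K$,
\[
r_J(h)=\sum_d\phi_d\bigl(r^K_{K\cap dJ}(h)\bigr),
\]
where $d$ runs through the $\sigma$-fixed minimal representatives of $W_K\backslash W/W_J$.
\end{lemma}
\begin{proof}
Each element of $W^J$ is uniquely a length additive product $ad$, where $d$ is a minimal double coset representative and $a\in W_K\cap W^{K\cap dJ}$. Let $\HH_{<d}$ be the right $\HH_J$-span of those $T_{a'd'}$ with $\ell(d')<\ell(d)$. It is stable under left multiplication by $T_c$ for $c\in W_K$.

By \eqref{eq:bernstein}, $\theta_\lambda T_d-T_d\theta_{d^{-1}\lambda}$ lies in $\HH_{<d}$. For $c\in W_{K\cap dJ}$ we have $T_cT_d=T_dT_{d^{-1}cd}$. Hence $\Theta_yT_d-T_d\phi_d(\Theta_y)\in\HH_{<d}$ for all $y\in\WW_{K\cap dJ}$.

Now write $h\sigma(T_a)=\sum_{a'}T_{a'}g_{a'}$ in the standard basis of $\HH_K$ over $\HH_{K\cap\sigma(d)J}$. The above, applied to $\sigma(d)$, gives
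\[
h\sigma(T_{ad})\in\sum_{a'}T_{a'\sigma(d)}\,\phi_{\sigma(d)}(g_{a'})+\HH_{<d}.
\]
The coefficient of $T_{ad}$ is $\phi_d(g_a)$ if $\sigma(d)=d$, and zero otherwise.
\end{proof}

The algebra $\HH_J$ is graded by $\Lambda_J=X_{\mathbb Q}/(\mathbb Q\Phi_J^\vee+(1-\sigma)X_{\mathbb Q})$, the degree of $T_c\theta_\lambda$ being the class of $\lambda$. The Frobenius preserves degrees, so $\overline\HH_J$ is graded as well. For $C\subseteq\Lambda_J$, let $g|_C$ be the sum of the components of $g$ with degree in $C$. We write $\lambda\in C$ if the class of $\lambda$ lies in $C$.

\begin{definition}
Let $\nu$ be dominant and $\sigma$-invariant, and let $J\subseteq L\subseteq\Delta_\nu$. Denote by $C^L_J(\nu)\subseteq\Lambda_J$ the image of $\nu+\sum_{\alpha\in L\setminus J}\mathbb Q_{>0}\alpha^\vee$. For $h\in\HH$, put
\[
\Pi^L_\nu(h)=\sum_{J\subseteq L}(-1)^{|L\setminus J|_\sigma}\,r_J(h)|_{C^L_J(\nu)}\in\HH_L.
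\]
\end{definition}

This induces a map $\overline\HH\to\overline\HH_L$. Explicitly, $\lambda\in C^L_J(\nu)$ means that
\begin{equation}\label{eq:cone}
\lambda^\diamond-\nu=\sum_{\alpha\in L}c_\alpha\alpha^\vee\qquad\text{with }c_\alpha>0\text{ for all }\alpha\in L\setminus J.
\end{equation}

\begin{proposition}\label{prop:projector}
Let $h$ be pure of slope $\nu'$. Then $\Pi^L_\nu(h)=r^{\Delta_\nu}_L(h)$ if $\nu'=\nu$, and $\Pi^L_\nu(h)=0$ otherwise. Consequently, for all $x\in\WW$,
\[
\Pi^{\Delta_\nu}_\nu(T_x)\equiv\sum_{\nu(\OO)=\nu}f_{x,\OO}T_\OO\qquad\text{in }\overline\HH.
\]
\end{proposition}
\begin{proof}
Put $K=\Delta_{\nu'}$. Expand each $r_J(h)$ by Lemma~\ref{lem:mackey}, and collect the terms according to $d$. So fix a $\sigma$-fixed element $d$ that is minimal in $W_Kd$. The vector $\eta=d^{-1}\nu'$ is $\sigma$-invariant.

For $\alpha\in\Delta$, the minimality of $d$ shows that $d\alpha\in K$ if and only if $\langle\eta,\alpha\rangle=0$. Hence $d\alpha<0$ if and only if $\langle\eta,\alpha\rangle<0$. Thus $d$ occurs in the expansion of $r_J(h)$ precisely when
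\begin{equation}\label{eq:occurs}
\langle\eta,\alpha\rangle\geq0\qquad\text{for all }\alpha\in J.
\end{equation}
Its term $\phi_d(r^K_{K\cap dJ}(h))$ depends on $J$ only through the set of $\alpha\in J$ with $\langle\eta,\alpha\rangle=0$.

By purity, $r^K_{K\cap dJ}(h)$ is a linear combination of elements $\Theta_y$ with $y=a^{-1}y'\sigma(a)$, where $a\in W_K$ and $\nu_{y'}=\nu'$. For these $y$, \eqref{eq:newton} gives $\nu_{d^{-1}yd}=\eta$. So the term is homogeneous of degree $\eta$ in $\HH_J$. It survives the truncation if and only if \eqref{eq:cone} holds for $\lambda=\eta$. We may therefore assume that $\eta-\nu=\sum_{\alpha\in L}c_\alpha\alpha^\vee$.

Suppose that some $\alpha\in L$ satisfies both $c_\alpha>0$ and $\langle\eta,\alpha\rangle>0$. Adding the $\sigma$-orbit of $\alpha$ to $J$, or removing it, preserves \eqref{eq:cone}, \eqref{eq:occurs} and the term itself. It reverses the sign. So the total contribution of $d$ is zero.

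Suppose that there is no such $\alpha$, and that some $J$ contributes. If $\alpha\in L$ has $\langle\eta,\alpha\rangle<0$, then $\alpha\notin J$ and hence $c_\alpha>0$. Since $L\subseteq\Delta_\nu$, we obtain
\[
c_\alpha\langle\eta-\nu,\alpha\rangle=c_\alpha\langle\eta,\alpha\rangle\leq0\qquad\text{for all }\alpha\in L.
\]
For a $W$-invariant inner product, this gives $(\eta-\nu,\eta-\nu)=\sum c_\alpha(\eta-\nu,\alpha^\vee)\leq0$. Thus $\eta=\nu$, which forces $\nu'=\nu$, $d=1$ and $J=L$. The corresponding term is $r^{\Delta_\nu}_L(h)$.

The last claim follows from Lemma~\ref{lem:pure}, because $r^K_K$ is the identity.
\end{proof}

\section{Double Bruhat graph}\label{sec:dbg}
It remains to compute $r_J(T_x)$. We recall the graph from \cite{NW,SchI}.

\begin{definition}
The \emph{double Bruhat graph} has vertex set $W$. Its labelled edges are
\[
a\xrightarrow{(\beta,m)}as_\beta,\qquad a\in W,\quad\beta\in\Phi^+,\quad m\in\mathbb Z,\quad m\geq\Phi^+(-a\beta).
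\]
The \emph{length} $\ell(p)$ of a path is its number of edges. Its \emph{weight} $\wt(p)$ is the sum of $m\beta^\vee$ over its edges. A path runs \emph{along} a sequence of distinct positive roots if the roots of its edges, read in order, form a subsequence.
\end{definition}

A reflection order $\beta_1\prec\cdots\prec\beta_{\#\Phi^+}$ comes from a reduced word $s_{\alpha_1}\cdots s_{\alpha_{\#\Phi^+}}$ for the longest element $w_0$. Putting $z_j=s_{\alpha_j}\cdots s_{\alpha_1}$, we have $\beta_j=z_{j-1}^{-1}\alpha_j$. The positive roots that $z_j$ makes negative are $\beta_1,\dotsc,\beta_j$.

Let $w_J$ be the longest element of $W_J$. Each $z\in W^J$ lies below $w_0w_J$ in the weak order. So we can fix, for each pair $(J,z)$, a reflection order with
\begin{equation}\label{eq:adapted}
z_k=z\quad\text{and}\quad z_n=w_0w_J,\qquad\text{where }k=\ell(z)\text{ and }n=\ell(w_0w_J).
\end{equation}
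Then $\{\beta_1,\dotsc,\beta_n\}=\Phi^+\setminus\Phi_J$.

\begin{definition}\label{def:paths}
Let $x=wt^\mu$, $v\in\LP(x)$ and $u\in vW^J$. Use the order \eqref{eq:adapted} for $z=v^{-1}u$. We denote by $P^J_u$ the set of pairs $p=(p_1,p_2)$ such that
\begin{enumerate}[(a)]
\item $p_1$ is a path from $u$ to some $a\in W$ along $(\beta_{k+1},\dotsc,\beta_n)$, and
\item $p_2$ is a path from some $a'\in aW_J$ to $\sigma(wu)$ along $(\sigma\beta_1,\dotsc,\sigma\beta_k)$.
\end{enumerate}
We put
\begin{align*}
\ell(p)&=\ell(p_1)+\ell(p_2),&\sgn(p)&=(-1)^{\ell(p_2)},\\
\lambda(p)&=u^{-1}\mu-\wt(p_1)-\sigma^{-1}\wt(p_2),&T(p)&=T_a^{-1}T_{a'}\in\HH_J.
\end{align*}
\end{definition}

For $J=\emptyset$, the two halves join to a path from $u$ to $\sigma(wu)$. For split $G$, these are the paths of the introduction. The set $P^\emptyset_v$ consists of the increasing paths from $v$ to $\sigma(wv)$, as used in \cite{SchI,SchII}.

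\begin{theorem}\label{thm:constant}
Let $x=wt^\mu$, $v\in\LP(x)$ and $\eta\in\Lambda_J$. Write $r_J(T_x)_\eta$ for the component of degree $\eta$.
\begin{enumerate}[(a)]
\item In $\overline\HH_J$, we have the finite expansion
\[
r_J(T_x)_\eta\equiv\sum_{u\in vW^J}\ \sum_{p\in P^J_u,\ \lambda(p)\mapsto\eta}\sgn(p)\,Q^{\ell(p)}\,\theta_{\lambda(p)}T(p).
\]
\item In $\mathbb Z(\!(q^{-1/2})\!)$, we have
\[
\chi\bigl(r_J(T_x)_\eta\bigr)=\sum_{u\in vW^J}\ \sum_{p\in P^\emptyset_u,\ \lambda(p)\mapsto\eta}\sgn(p)\,Q^{\ell(p)}q^{\langle\lambda(p),\rho\rangle}.
\]
\end{enumerate}
\end{theorem}

We will compute the trace in a basis of intertwining elements. Let $\mathcal A'\subseteq\HH'_J\subseteq\HH'$ be the localizations at the central element $\prod_{\alpha\in\Phi}(1-\theta_{\alpha^\vee})$. For $\alpha\in\Delta$, put
\[
\iota_{s_\alpha}=T_{s_\alpha}-\frac{Q}{1-\theta_{-\alpha^\vee}}.
\]
Let $\iota_z$ be the product of these elements along a reduced word for $z$. By \eqref{eq:bernstein},
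\[
\iota_z\in T_z+\sum_{y<z}T_y\mathcal A',\qquad\iota_zf=z(f)\iota_z\quad(f\in\mathcal A').
\]
So the $\iota_z$ form a basis of $\HH'$ over $\mathcal A'$. Since $W$ acts faithfully on the domain $\mathcal A'$, the elements with the commutation rule of $\iota_z$ are exactly those of $\iota_z\mathcal A'$. It follows that $\iota_z$ is independent of the reduced word, and that $\iota_y\iota_z\in\iota_{yz}\mathcal A'$ for all $y,z$. Moreover $\HH'=\bigoplus_{z\in W^J}\iota_z\HH'_J$.

For a sequence $\gamma$ of distinct positive roots, put
\[
E^\pm_\gamma(a,a')=\sum_p(\pm Q)^{\ell(p)}\theta_{-\wt(p)},
\]
summed over the paths from $a$ to $a'$ along $\gamma$. We regard this as an element of $\mathcal A'$ by summing the geometric series in the labels. An edge from $a$ with root $\beta$ then contributes the factor $\pm e(a,\beta)$, where
\[
e(a,\beta)=Q\,\theta_{-\beta^\vee}^{\,\Phi^+(-a\beta)}\big/(1-\theta_{-\beta^\vee}).
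\]

\begin{lemma}\label{lem:paths}
For any reflection order, $0\leq k\leq n\leq\#\Phi^+$ and $a\in W$, we have
\begin{align*}
T_{az_k^{-1}}\,\iota_{z_k}&=\sum_{a'\in W}T_{a'}\,E^-_{(\beta_1,\dotsc,\beta_k)}(a',a),\\
\iota_{z_nz_k^{-1}}\,T^{-1}_{az_k^{-1}}&=\sum_{a'\in W}z_n\bigl(E^+_{(\beta_{k+1},\dotsc,\beta_n)}(a,a')\bigr)\,T^{-1}_{a'z_n^{-1}}.
\end{align*}
\end{lemma}
\begin{proof}
Let $c\in W$, and let $s=s_\alpha$ be simple. Treating the cases $cs>c$ and $cs<c$ separately, the quadratic relation gives
\[
T_c\iota_s=T_{cs}-T_c\,e(c,\alpha),\qquad\iota_sT_c^{-1}=T_{cs}^{-1}+s(e(c,\alpha))\,T_c^{-1}.
\]
We also have $z_j^{-1}=s_{\beta_j}z_{j-1}^{-1}$ and $e(az_{j-1}^{-1},\alpha_j)=z_{j-1}(e(a,\beta_j))$. Denote the two left sides in the lemma by $A_k(a)$ and $B_k(a)$. Then
\begin{align*}
A_j(a)&=A_{j-1}(a)-A_{j-1}(as_{\beta_j})\,e(as_{\beta_j},\beta_j),&A_0(a)&=T_a,\\
B_{j-1}(a)&=B_j(a)+z_n(e(a,\beta_j))\,B_j(as_{\beta_j}),&B_n(a)&=T^{-1}_{az_n^{-1}}.
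\end{align*}
The right sides satisfy the same recursions, as one sees by asking whether the last, respectively first, edge has root $\beta_j$.
\end{proof}

For $h\in\HH'$, let $\Top(h)\in\HH'_J$ be the coefficient of $T_{w_0w_J}$ in the basis $(T_z)_{z\in W^J}$. As $w_0w_J$ is the largest element of $W^J$, this is also the coefficient of $\iota_{w_0w_J}$ in the basis $(\iota_z)_{z\in W^J}$.

\begin{lemma}\label{lem:top}
For $a,a'\in W$, the element $\Top(T^{-1}_{aw_Jw_0}T_{a'})$ equals $T_a^{-1}T_{a'}$ if $a'\in aW_J$, and is zero otherwise.
\end{lemma}
\begin{proof}
We work in the finite Hecke algebra of $W$. Let $\pr$ be the projection onto the span of the $T_c$ with $c\in W_J$, along the other basis vectors. It is left and right linear over this span.

We claim that $\Top(h)=T_{w_J}^{-1}\pr(T_{w_0}h)$. It suffices to take $h=T_d$ with $d\in W^J$. The product $T_{w_0}T_d$ is $T_{w_0d}$ plus a combination of the $T_{w_0y}$ with $y<d$. So its projection is $T_{w_J}$ if $d=w_0w_J$, and zero otherwise. This proves the claim.

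Write $a=dc$ and $a'=d'c'$ with $d,d'\in W^J$ and $c,c'\in W_J$. Then
\[
T_{w_0}T^{-1}_{aw_Jw_0}=T_{w_Ja^{-1}}=T_{w_J}T_c^{-1}T_{d^{-1}}.
\]
So the element in question is $T_c^{-1}\pr(T_{d^{-1}}T_{d'})T_{c'}$. Recall that the coefficient of $T_1$ in $T_{y^{-1}}T_{y'}$ is $\delta_{y,y'}$. For $y\in W_J$, the coefficient of $T_y$ in $T_{d^{-1}}T_{d'}$ is thus that of $T_1$ in $T_{d^{-1}}T_{d'y^{-1}}$, namely $\delta_{d,d'y^{-1}}$. Hence $\pr(T_{d^{-1}}T_{d'})=\delta_{d,d'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
By Lemma~\ref{lem:theta}\,(b), we may replace $T_x$ by
\[
h=\theta_{v^{-1}\mu}T_v^{-1}\sigma(T_{wv}).
\]
Fix $z\in W^J$, put $u=vz$, and use the order \eqref{eq:adapted}. Let $D^J_z\in\HH'_J$ be the coefficient of $\iota_z$ in $h\sigma(\iota_z)$. The first identity of Lemma~\ref{lem:paths} gives
\[
\sigma(T_{wv}\iota_z)=\sum_{a'}T_{a'}\,E^-_{(\sigma\beta_1,\dotsc,\sigma\beta_k)}(a',\sigma(wu)).
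\]

The coefficient of $\iota_z$ in any $g\in\HH'$ is $\Top(\iota_{z_nz^{-1}}g)$. Indeed, $\iota_{z_nz^{-1}}\iota_z=\iota_{z_n}$, and the summands for other cosets of $W_J$ are sent to summands for other cosets. Also $\Top(z_n(f)g)=f\Top(g)$ for $f\in\mathcal A'$. The second identity of Lemma~\ref{lem:paths} and Lemma~\ref{lem:top} now yield
\begin{equation}\label{eq:diagonal}
D^J_z=\theta_{u^{-1}\mu}\sum_{a\in W}\ \sum_{a'\in aW_J}E^+_{(\beta_{k+1},\dotsc,\beta_n)}(u,a)\;T_a^{-1}T_{a'}\;E^-_{(\sigma\beta_1,\dotsc,\sigma\beta_k)}(a',\sigma(wu)).
\end{equation}

\emph{Part (a).} The element $\delta=\prod_{\beta\in\Phi^+\setminus\Phi_J}(1-\theta_{-\beta^\vee})$ is $\sigma$-invariant and central in $\HH_J$. By Lemma~\ref{lem:paths}, the families $(T_z)$ and $(\iota_z)$, for $z\in W^J$, differ by a unitriangular matrix over $\HH_J[\delta^{-1}]$. So $r_J(h)-\sum_zD^J_z$ is a sum of twisted commutators in this ring.

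Expand $\delta^{-1}$ into geometric series in the $\theta_{-\beta^\vee}$. The classes of these coroots in $\Lambda_J$ lie in an open half space, so each degree receives finitely many terms. In particular, each homogeneous component of a twisted commutator is a finite sum of twisted commutators of $\HH_J$. Take the component of degree $\eta$ in \eqref{eq:diagonal}, and use $g\theta_{-\wt(p_2)}\equiv\theta_{-\sigma^{-1}\wt(p_2)}g$. This gives (a).

\emph{Part (b).} Send a homogeneous $g\in\HH_J$ of degree $\eta$ to $\chi(g)e^\eta$. This defines a $\sigma$-invariant homomorphism $\chi_J$ to the commutative ring $\mathbb Z[\Lambda_J](\!(q^{-1/2})\!)$. Each $1-\theta_{\alpha^\vee}$ becomes a unit, because $\langle\alpha^\vee,\rho\rangle\neq0$. So $\chi_J$ extends to $\HH'_J$, and $\chi_J(r_J(h))=\sum_{z\in W^J}\chi_J(D^J_z)$.

For $\alpha\in J$ we have $\chi_J(\iota_{s_\alpha})=q^{1/2}-Q/(1-q^{-1})=0$. By definition, $D^J_z-D^\emptyset_z$ lies in $\sum_{1\neq c\in W_J}\iota_c\mathcal A'$. Hence $\chi_J(D^J_z)=\chi_J(D^\emptyset_z)$. Now insert \eqref{eq:diagonal} with the empty set in place of $J$. The geometric series converge in the target ring, and the coefficient of $e^\eta$ gives (b).
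\end{proof}

\section{Affine Deligne--Lusztig varieties}\label{sec:adlv}
Throughout this section, let $x=wt^\mu\in\WW$ and $v\in\LP(x)$. Let $[b]$ be any $\sigma$-conjugacy class with $\kappa(b)=\kappa(x)$. Put $\nu=\nu(b)$ and $K=\Delta_\nu$.

\begin{definition}
Let $L\subseteq K$ and $u\in W$. Denote by $D_L(u)$ the union of the $\sigma$-orbits of those $\alpha\in L$ with $v^{-1}u\alpha<0$. Let $P_u(\nu,L)$ be the set of $p\in P^\emptyset_u$ such that
\[
\lambda(p)^\diamond-\nu=\sum_{\alpha\in L}c_\alpha\alpha^\vee,\qquad\text{where }c_\alpha>0\iff\alpha\in D_L(u).
\]
We put
\[
S_L(x,\nu)=\sum_{u\in W}(-1)^{|D_L(u)|_\sigma}\sum_{p\in P_u(\nu,L)}\sgn(p)\,Q^{\ell(p)}q^{\langle\lambda(p),\rho\rangle}\in\mathbb Z(\!(q^{-1/2})\!).
\]
\end{definition}

The series converges, since only finitely many paths have $\langle\lambda(p),\rho\rangle$ above a given bound. We can now prove the main result.

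\begin{theorem}\label{thm:main}
\begin{enumerate}[(a)]
\item We have $N_{x,b}=q^{\ell(x)/2}S_K(x,\nu)$. In particular, $X_x(b)\neq\emptyset$ if and only if $S_K(x,\nu)\neq0$. In that case
\[
\dim X_x(b)=\tfrac12\ell(x)+\deg_qS_K(x,\nu)-\langle\nu,2\rho\rangle,
\]
and the leading coefficient of $S_K(x,\nu)$ is the number of $J_b(F)$-orbits of top dimensional irreducible components.
\item In $\overline\HH$, we have the finite expansion
\[
\sum_{\OO\subset[b]}f_{x,\OO}T_\OO\equiv\sum_{J\subseteq K}(-1)^{|K\setminus J|_\sigma}\sum_{u\in vW^J}\ \sum_{\substack{p\in P^J_u\\ \lambda(p)\in C^K_J(\nu)}}\sgn(p)\,Q^{\ell(p)}\,\theta_{\lambda(p)}T(p).
\]
\item For each $\OO\subset[b]$ there is an $R$-linear map $\varphi_\OO:\overline\HH\to\mathbb Q(q^{1/2})$, independent of $x$, with the following properties. The polynomial $f_{x,\OO}$ is the image under $\varphi_\OO$ of the path sum in (b). For each $c\in W$, the function $\lambda\mapsto\varphi_\OO(\theta_\lambda T_c)$ is an exponential polynomial on $X$, that is, its translates span a finite dimensional space.
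\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Part (a).} We show more generally that
\begin{equation}\label{eq:SL}
\chi\bigl(\Pi^L_\nu(T_x)\bigr)=S_L(x,\nu)\qquad\text{for all }L\subseteq K.
\end{equation}
Insert Theorem~\ref{thm:constant}\,(b) into the definition of $\Pi^L_\nu$. A path $p\in P^\emptyset_u$ can only occur if $\lambda(p)^\diamond-\nu$ has the form $\sum_{\alpha\in L}c_\alpha\alpha^\vee$. The coefficient $c_\alpha$ has a constant value $c_o$ on each $\sigma$-orbit $o$.

The path occurs for $J$ precisely when $J\cap D_L(u)=\emptyset$ and $c_\alpha>0$ on $L\setminus J$. Writing $[\,\cdot\,]$ for a truth value, the signs of these $J$ add up to
\[
\prod_{o\in L/\sigma}\bigl([o\not\subseteq D_L(u)]-[c_o>0]\bigr).
\]
This equals $(-1)^{|D_L(u)|_\sigma}$ if $p\in P_u(\nu,L)$, and zero otherwise. So \eqref{eq:SL} holds.

The character $\chi$ factors through $\overline\HH$, with $\chi(T_\OO)=q^{\ell(\OO)/2}$. Part (a) now follows from Proposition~\ref{prop:projector} and Theorem~\ref{thm:he}.

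\emph{Part (b).} Combine Proposition~\ref{prop:projector} with Theorem~\ref{thm:constant}\,(a). To see that the sum is finite, note that all edges of $p\in P^J_u$ have roots outside $\Phi_J$. If $\lambda(p)\in C^K_J(\nu)$, then each $\alpha^\vee$ with $\alpha\in\Delta\setminus J$ has a non-negative coefficient in $\lambda(p)^\diamond-\nu$. This bounds all labels of $p$.

\emph{Part (c).} There are finitely many $\OO\subset[b]$. Indeed, their minimal lengths are bounded by Theorem~\ref{thm:he}\,(b), and conjugation by length zero elements moves their minimal length elements into one coset of the affine Weyl group.

Extend scalars to $\mathbb Q(q^{1/2})$. Then $\overline\HH$ is a finite module over the finitely generated algebra $\mathcal A^W$. By Krull's intersection theorem, the submodules $\mathfrak a\overline\HH$ have zero intersection as $\mathfrak a$ runs through the ideals of finite codimension. So for one such $\mathfrak a$, the $T_\OO$ with $\OO\subset[b]$ remain linearly independent in $\overline\HH/\mathfrak a\overline\HH$.

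Choose linear forms $\varphi_\OO$ on this quotient with $\varphi_\OO(T_{\OO'})=\delta_{\OO,\OO'}$ for $\OO'\subset[b]$. Applying $\varphi_\OO$ to (b) gives $f_{x,\OO}$. The form $f\mapsto\varphi_\OO(fT_c)$ on $\mathcal A$ vanishes on the ideal $\mathfrak a\mathcal A$, which has finite codimension. Hence its translates span a finite dimensional space.
\end{proof}

\begin{example}
Let $G=\GL_3$, $x=w_0t^{(1,0,0)}$ and $v=1$, and let $\nu=(\frac13,\frac13,\frac13)$. Here $\mu$ is singular and $\nu$ is not integral. Write $\Delta=\{\alpha_1,\alpha_2\}$, with simple reflections $s_1,s_2$.

For $u=1$, a path either has the single root $\alpha_1+\alpha_2$ or uses all three positive roots. Its weight must involve both simple coroots. The two kinds of paths contribute
\[
\frac{Qq^{-1}}{1-q^{-2}}+Q\Bigl(1+\frac1{1-q^{-2}}\Bigr)=q^{1/2}+Q.
\]
For $u=s_2$, the paths with one edge $(\alpha_1,m)$, $m\geq1$, contribute $-Q\sum_{m\geq1}q^{1-m}=-q^{1/2}$. No other path meets the sign conditions. Since $\ell(x)=5$, we get $N_{x,b}=q^{5/2}Q=q^3-q^2$. So $X_x(b)$ has dimension $3$, with one orbit of top dimensional components.
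\end{example}

Next we give a range in which the formula has no signs. For $\alpha\in\Delta$, let $\omega_\alpha\in\mathbb Q\Phi$ be the sum of the fundamental weights belonging to the $\sigma$-orbit of $\alpha$.

\begin{corollary}\label{cor:stable}
Choose $v\in\LP(x)$ with $v^{-1}\mu$ dominant. Suppose that
\[
\langle v^{-1}\mu,\alpha\rangle>\langle v^{-1}\mu-\nu,\omega_\alpha\rangle\qquad\text{for all }\alpha\in\Delta,
\]
where equality is allowed for $\alpha\in K$. Let $P$ be the set of increasing paths $p$ from $v$ to $\sigma(wv)$ with $\nu-\lambda(p)^\diamond\in\sum_{\alpha\in K}\mathbb Q_{\geq0}\alpha^\vee$. Then
\[
N_{x,b}=q^{\ell(x)/2}\sum_{p\in P}Q^{\ell(p)}q^{\langle\lambda(p),\rho\rangle}.
\]
Thus $X_x(b)\neq\emptyset$ if and only if $P\neq\emptyset$. In that case
\[
\dim X_x(b)=\max_{p\in P}\Bigl(\tfrac12(\ell(x)+\ell(p))+\langle\lambda(p)-2\nu,\rho\rangle\Bigr),
\]
and the paths attaining the maximum count the $J_b(F)$-orbits of top dimensional components.
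\end{corollary}
\begin{proof}
Let $u=vz$ with $z\neq1$, and pick $\alpha\in\Delta$ with $z\alpha<0$. Then $z^{-1}\geq s_\alpha$ in the Bruhat order, so $u^{-1}\mu\leq s_\alpha v^{-1}\mu$ in the dominance order. Each $p\in P^\emptyset_u$ therefore satisfies
\[
\langle\lambda(p)-\nu,\omega_\alpha\rangle\leq\langle v^{-1}\mu-\nu,\omega_\alpha\rangle-\langle v^{-1}\mu,\alpha\rangle.
\]
For $p\in P_u(\nu,K)$, the left side would be zero if $\alpha\notin K$, and positive if $\alpha\in K$. Both contradict the hypothesis. So only $u=v$ contributes to $S_K(x,\nu)$, and $P_v(\nu,K)=P$.
\end{proof}

\begin{example}\label{ex:sharp}
The inequality cannot be weakened. Let $G=\GL_3$ and $x=w_0t^\mu$, where $a=\langle\mu,\alpha_1\rangle\geq1$ and $\langle\mu,\alpha_2\rangle$ is large. Put $\nu=\mu-c\alpha_1^\vee-(a+3)\alpha_2^\vee$ with $c\in\{a,a+1\}$. This is a regular Newton point, and only $u=1$ and $u=s_1$ can contribute.

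Up to the factor $q^{\langle\nu,\rho\rangle}$, the term $u=1$ is $(c+1)Q^3$. The paths for $u=s_1$ run along $(\alpha_1+\alpha_2,\alpha_2,\alpha_1)$. They use either $\alpha_2$ alone or all three roots, and in the second case the last label is positive. They contribute $Q$ if $c=a$, and $-Q^3$ if $c=a+1$. So the formula for $N_{x,b}$ in Corollary~\ref{cor:stable} fails at equality. One step further, the count of components fails as well.
\end{example}

\begin{corollary}\label{cor:time}
Fix $G$. Any given coefficient of $N_{x,b}$, and the answers to (Q1)--(Q3), can be computed in time polynomial in the number of digits of the input.
\end{corollary}
\begin{proof}
The number of choices for $u$ and for the unlabelled path underlying $p$ is bounded in terms of $G$. Fix these, together with the value of $\langle\lambda(p),\rho\rangle$. The labels for which $p\in P_u(\nu,K)$ are then the lattice points of a rational polytope of dimension at most $\#\Phi^+$. They all contribute the same term. In fixed dimension, lattice points can be counted in polynomial time \cite{Bar}. This computes any coefficient of $S_K(x,\nu)$.

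Suppose that $N_{x,b}\neq0$. Since $f_{x,\OO}\in\mathbb Z_{\geq0}[Q]$ and $\ell(\OO)\geq\langle\nu,2\rho\rangle$, the degree of $S_K(x,\nu)$ is at least $\langle\nu,\rho\rangle$. The virtual dimension bound \cite[Theorem~2.30]{He16} gives $\dim X_x(b)\leq\frac12(\ell(x)+\#\Phi^+)-\langle\nu,\rho\rangle$. So the degree is at most $\langle\nu,\rho\rangle+\frac12\#\Phi^+$. Hence $\#\Phi^++1$ coefficients suffice to answer (Q1)--(Q3).
\end{proof}

For $G=\GL_n$, the sums $S_L$ with varying $L$ separate the classes inside $[b]$. Let $d_1/e_1>\cdots>d_r/e_r$ be the distinct entries of $\nu$, in lowest terms, and let $k_je_j$ be the multiplicity of $d_j/e_j$. The conjugacy class of $at^\lambda$ is determined by the lengths of the cycles of $a$, together with the average of $\lambda$ over each cycle. So the classes in $[b]$ are indexed by tuples $\pi=(\pi^1,\dotsc,\pi^r)$, where $\pi^j$ is a partition of $k_j$. The class $\OO_\pi$ has cycles of lengths $e_j\pi^j_i$ and average $d_j/e_j$. Let $L(\pi)\subseteq K$ correspond to the standard Levi subgroup with block sizes $e_1\pi^1_1,e_1\pi^1_2,\dotsc,e_2\pi^2_1,\dotsc$.

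Define symmetric functions $g_k$ in an alphabet $Y=(Y_1,Y_2,\dotsc)$ by
\[
1+Q\sum_{k\geq1}g_k(Y)\,\zeta^k=\prod_i\frac{1-q^{-1/2}Y_i\zeta}{1-q^{1/2}Y_i\zeta}.
\]
Take one alphabet $Y^j$ for each $j$. Put $g_\pi=\prod_{j,i}g_{\pi^j_i}(Y^j)$, and let $m_\pi=\prod_jm_{\pi^j}(Y^j)$ be the product of monomial symmetric functions. At $q=1$, the function $g_k$ is the $k$-th power sum. So the $g_\pi$ are linearly independent, and the next identity determines every class polynomial.

\begin{theorem}\label{thm:GL}
Let $G=\GL_n$. Then
\[
\sum_\pi f_{x,\OO_\pi}\,g_\pi=q^{-\langle\nu,\rho\rangle}\sum_\pi S_{L(\pi)}(x,\nu)\,m_\pi.
\]
\end{theorem}
\begin{proof}
We first choose pure representatives. Let $\tau\in\WW_K$ be the element of length zero in $\WW_K$ with $\nu_\tau=\nu$. Cut the $j$-th block of $K$ into $e_j$ consecutive segments of $k_j$ positions. The finite part of $\tau$ permutes these segments in a single cycle and preserves the order within them.

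Let $c_\pi\in W_K$ be supported on the first segment of each block, where it is a Coxeter element of the Young subgroup of type $\pi^j$. Each simple reflection in $c_\pi$ merges two cycles of $\tau$. So $c_\pi\tau$ lies in $\OO_\pi$. It has minimal length in its $\WW_K$-class, because a reflection changes the number of cycles by one.

Write $T^K_y$ for the standard basis of $\HH_K$. By \cite[Theorem~5.1]{HN15}, taken with the subset $\Delta_\nu$, we have $T_\OO\equiv T^K_y$ if $y\in\OO\cap\WW_K$ satisfies $\nu_y=\nu$ and has minimal length in its $\WW_K$-class. Thus $h_\pi=T_{c_\pi}T^K_\tau$ represents $T_{\OO_\pi}$. Every subword $c'$ of $c_\pi$ satisfies $\nu_{c'\tau}=\nu$. So $h_\pi$ is pure, by Lemma~\ref{lem:theta} applied to $\HH_K$. Proposition~\ref{prop:projector} and \eqref{eq:SL} give
\[
S_L(x,\nu)=\sum_\pi f_{x,\OO_\pi}\tr\bigl(h_\pi\mid\HH_K\otimes_{\HH_L}\chi\bigr).
\]
It remains to show that for $L=L(\pi')$ this trace is $q^{\langle\nu,\rho\rangle}$ times the coefficient of $m_{\pi'}$ in $g_\pi$. We reduce this to the computation behind Ram's Frobenius formula \cite{Ram}.

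The vector $\Theta_y\otimes\chi(\Theta_y)^{-1}$ depends only on the coset $y\WW_L$, and these vectors form a basis. Encode a coset $aW_L$ by the word whose $i$-th letter is the block of $L$ containing $a^{-1}(i)$. The letters in the $j$-th block of $K$ have multiplicities $e_j\pi'^j_i$. The simple reflection at two adjacent positions of a block acts by $q^{1/2}$ if their letters agree. Otherwise it acts by a multiple of their exchange, plus $Q$ times the identity if the letters decrease.

By Lemma~\ref{lem:theta}\,(b), $T^K_\tau$ permutes the segments and multiplies by $\chi(T^K_\tau)$. This scalar is $q^{\langle\nu,\rho\rangle}$, since $(T^K_\tau)^m=\theta_{m\nu}$ for suitable $m$. The element $T_{c_\pi}$ changes only the first segment of each block. So a word contributes to the trace only if all segments within each block agree. Its contribution is then $q^{\langle\nu,\rho\rangle}$ times the diagonal entry of $T_{c_\pi}$ at the first segments, whose letters have multiplicities $\pi'^j_i$.

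Each simple reflection occurs at most once in $c_\pi$, so an exchange of distinct letters cannot be undone. The diagonal entry is therefore a product over the parts of $\pi$. A part of size $k$ contributes zero unless its letters weakly decrease. If they do, and take $l$ distinct values, it contributes $q^{(k-l)/2}Q^{l-1}$. This is the coefficient of the corresponding monomial in $g_k$, as required.
\end{proof}

\begin{remark}
At hyperspecial level, the method gives a formula without signs for every $[b]$. Let $G$ be unramified and $\mu$ dominant, with $\kappa(t^\mu)=\kappa(b)$. Put $\mathbf e=\sum_{a\in W}q^{\ell(a)/2}T_a$. Macdonald's formula (see \cite{NR}) states that
\[
\sum_{x\in Wt^\mu W}q^{\ell(x)/2}T_x=q^{\langle\mu,\rho\rangle}\,\mathbf e\sum_\lambda H_\mu(\lambda)\,\theta_\lambda,
\]
where the last sum is the Hall--Littlewood polynomial with parameter $q^{-1}$. This sum is central. Moreover, $r_J(\mathbf e)$ has degree zero and $\chi(r_J(\mathbf e))=\chi(\mathbf e)$ for all $J$. Proposition~\ref{prop:projector} therefore gives
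\[
\sum_{x\in Wt^\mu W}N_{x,b}=\chi(\mathbf e)\sum_{\lambda}q^{\langle\mu+\lambda,\rho\rangle}H_\mu(\lambda),
\]
summed over the $\lambda\in X$ with $\nu-\lambda^\diamond\in\sum_{\alpha\in K}\mathbb Q_{\geq0}\alpha^\vee$. Each summand counts the points of a semi-infinite orbit inside a Schubert cell of the affine Grassmannian. The constant term of $H_\mu(\lambda)\in\mathbb Z[q^{-1}]$ is a weight multiplicity for the dual group. For the largest permitted $\lambda^\diamond$, these are the multiplicities in the Chen--Zhu conjecture, proved in \cite{ZZ,Nie}. In this sense, Theorem~\ref{thm:main} extends that count to Iwahori level and to all coefficients of $N_{x,b}$.
\end{remark}

\end{document}
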